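\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{times}

\newcommand{\opt}{\mathit{opt}}
\newcommand{\lp}{\mathit{lp}}
\newcommand{\val}{\mathit{val}}
\newcommand{\eps}{\epsilon}

\def\qed{\hfill\rule{2mm}{2mm}\medskip}
\def\proof{\noindent{\bf Proof. \ }}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{$3/2+\eps$ Approximation for Maximum Leaf Spanning Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a connected undirected graph, Maximum Leaf Spanning Tree asks for a
spanning tree with as many leaves as possible. Lu and Ravi obtained
approximation ratio 3 in 1992, and Solis-Oba obtained ratio 2 in 1998. To our
knowledge, no smaller ratio has been found since for general graphs.

We give a deterministic polynomial-time algorithm with ratio $3/2+\eps$, for
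every fixed $\eps>0$. As in the method of Calinescu (2012) for Min-Power
Strong Connectivity, stars are inserted into an oriented spanning tree, the
tree arcs they cover are dropped, and progress is guaranteed by a fractional
cover of these arcs. We insert small connected groups of stars, and measure
progress by a potential function computed from the fractional cover itself.

The factor $3/2+\eps$ also bounds the gap between the optimum and the linear
program that supplies the cover.
\end{abstract}

\section{Introduction}

The input of {\em Maximum Leaf Spanning Tree} is a connected simple undirected
graph $G=(V,E)$, and the goal is a spanning tree of $G$ with the maximum number
of vertices of degree one. In a wireless network these are the nodes that never
have to relay a broadcast. The problem is NP-hard \cite{GJ79} and MAX SNP-hard
\cite{GMM94}, so it has no approximation scheme unless P $=$ NP.

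Lu and Ravi \cite{LR92} analyzed local search by exchanges of one and two
edges, and proved ratios 5 and 3. They later reached ratio 3 in almost linear
time \cite{LR98}. Solis-Oba \cite{S98} (journal version \cite{SBL17}) obtained
ratio 2 by growing a forest with prioritized expansion rules, and Liao and Lu
\cite{LL23} gave a simpler algorithm with the same ratio. As far as we know, it
has remained open whether any ratio below 2 is achievable in polynomial time.

We answer this question with ratio $3/2+\eps$. Our use of stars is inspired by the
algorithm of Calinescu \cite{C12}, which improved the factor of 2 for a
different problem, Min-Power Strong Connectivity. That algorithm keeps a set of
arcs of a spanning tree, and repeatedly adds a star and removes the arcs made
redundant by it. A profitable star exists because the stars of the optimum, or
of a linear programming solution, cover the tree fractionally.

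Ratios below 2 were known for restricted inputs. For cubic graphs, a sequence
of papers gave $7/4$ \cite{LZ02}, $5/3$ \cite{CFMW07} and $3/2$ \cite{BZ11}.
Our result extends the last bound, up to $\eps$, to all graphs. For
arborescences in acyclic digraphs the ratio $7/5$ is achievable \cite{FL23},
while for general digraphs \cite{DT09} gives ratio 92. Minimizing the number of
non-leaves is the Connected Dominating Set problem, whose approximability is
logarithmic \cite{GK98}.

Our upper bound on the optimum is a fractional cover in the spirit of
\cite{C12}. In a rooted spanning tree, every vertex other than the root has one
arc, leading to its parent. A star covers this arc if it offers the vertex a
parent, and a vertex becomes a leaf once the arcs from all its children are
dropped. Inserting one star may close a cycle, and the repair may cost as much
as the star gains. We therefore insert connected groups of stars, which we call
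components, so that one repair serves the whole group. Components of bounded
size, and linear programs over them, are familiar from Steiner Tree
\cite{BD97,BGRS13}.

Where \cite{C12} has a greedy rule, we use non-oblivious local search
\cite{KMSV98}, which optimizes a potential in place of the true objective.
Harmonic potentials were used in this way by Traub and Zenklusen \cite{TZ22}
for Tree Augmentation and Steiner Tree, and by Gupta, Lee, and Li \cite{GLL23}
for Set Cover. With the harmonic potential, our analysis would give only
$2+\eps$. The new ingredient is that every vertex gets its own potential,
determined by the extent to which it is a leaf in the fractional cover.

\section{Preliminaries}
\label{s_prel}

All graphs are simple and connected, and have $n\geq 3$ vertices. We write
$L(T)$ for the number of leaves of a tree $T$, and $\opt$ for the maximum of
$L(T)$ over the spanning trees of $G$. In a rooted tree $T$, the number of
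children of $v$ is $d_T(v)$. A non-root vertex $v$ is a leaf exactly when
$d_T(v)=0$. The $m$-th harmonic number is $H_m=\sum_{i=1}^m 1/i$.

The repairs mentioned above will cost a small multiple of $n$ in total. This is
not affordable on a long cycle, for example, where $\opt=2$. So we first make
$n$ proportional to $\opt$. Call a graph {\em reduced} if no two vertices of
degree two are adjacent. Reductions of the following kind, and the linear size
bound they give, are known from parameterized algorithms \cite{FMRS00,EFLR05}.
We include proofs for completeness.

\begin{lemma}
\label{l_reduce}
From $G$ one can compute in polynomial time a reduced graph $G'$ with the same
optimum. Every spanning tree of $G'$ can be converted in polynomial time into a
spanning tree of $G$ with the same number of leaves.
\end{lemma}

\proof
While there is an edge $uv$ with both ends of degree two, contract it if it is
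a bridge, and delete it otherwise. Each step decreases the number of edges. We
check that each step has the stated properties.

If $uv$ is a bridge, then so are the other edges at $u$ and at $v$. These three
edges belong to every spanning tree, and neither $u$ nor $v$ is ever a leaf.
The contraction leaves a simple graph with at least three vertices, and gives a
bijection between spanning trees that preserves the number of leaves.

If $uv$ is not a bridge, it suffices to show that some optimum tree avoids it.
Let $T$ be an optimum tree containing $uv$. Suppose one end, say $u$, is a leaf
of $T$, and let $ua$ be the other edge of $G$ at $u$. Replace $uv$ by $ua$.
Then $v$ becomes a leaf, and only $a$ can stop being one. Suppose now that
neither end is a leaf. Replace $uv$ by another edge of $G$ joining the two
parts of $T-uv$. This edge is incident to neither $u$ nor $v$, since all their
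edges are in $T$. So $u$ and $v$ become leaves, and at most two leaves are
lost.
\qed

\begin{lemma}
\label{l_size}
A reduced graph has $n\leq 12\,\opt$.
\end{lemma}

\proof
Let $T$ be an optimum tree. It has at most $2\,\opt-2$ vertices of degree other
than two, and they split $T$ into at most $2\,\opt-3$ paths. It is enough to
show that each of these paths has at most five interior vertices.

Suppose $a_1,\ldots,a_6$ are consecutive vertices of degree two in $T$. As the
graph is reduced, some $u\in\{a_3,a_4\}$ is incident to an edge $uw\notin T$.
The path of $T$ from $u$ to $w$ begins $u,p,q$, with
$p,q\in\{a_1,\ldots,a_6\}$. If $w=q$, replace $up$ by $uw$. Then $p$ becomes a
leaf and no leaf is lost. If $w\neq q$, replace $pq$ by $uw$. Then $p$ and $q$
become leaves, and only $w$ can stop being one. Both cases contradict the
optimality of $T$.
\qed

\section{The Approximation Algorithm}
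\label{s_alg}

Our main result is the following.

\begin{theorem}
\label{t_main}
For every fixed $\eps>0$, Maximum Leaf Spanning Tree has a deterministic
polynomial-time algorithm with approximation ratio $3/2+\eps$.
\end{theorem}

The proof has four steps.
\begin{enumerate}
\item Subsection \ref{ss_alg} defines components, fractional covers and the
potential, and states the algorithm.
\item Lemma \ref{l_insert} shows that inserting a component produces a spanning
tree, and bounds the cost of the repair.
\item Subsection \ref{ss_analysis} begins with the upper bound: an optimum tree
gives a fractional cover of large value (Lemma \ref{l_cover}).
\item Lemmas \ref{l_vertex}--\ref{l_output} average the effect of an insertion
over the cover, and conclude that the output has almost two thirds of its
value.
\end{enumerate}

\subsection{The algorithm}
\label{ss_alg}

We may assume $\eps\leq 1/2$. Let $k$ be the least positive integer with
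\begin{equation}
\label{e_k}
\frac{12\,(7+2H_{2k})}{k}\leq\frac{\eps}{3},
\end{equation}
so that $k=O(\eps^{-1}\log\eps^{-1})$. By Lemma \ref{l_reduce} we may assume
that $G$ is reduced. We may also assume $n\geq k$, since smaller graphs can be
solved by enumeration. Fix any vertex $r$ and let $V'=V\setminus\{r\}$. From
now on, all spanning trees are rooted at $r$.

A {\em component} $Q$ is a subtree of $G$ with at least one and at most $2k$
edges, rooted at a vertex called its {\em top}. The other vertices of $Q$ form
its {\em body} $B(Q)$, and we require $r\notin B(Q)$. For $v\in B(Q)$, let
$s_Q(v)$ be the number of children of $v$ in $Q$, that is, the size of the star
of $Q$ centered at $v$. For all other vertices, including the top, let
$s_Q(v)=0$. Let $\lambda(Q)$ be the number of vertices $v\in B(Q)$ with
$s_Q(v)=0$.

A {\em fractional cover} assigns a number $x_Q\geq 0$ to every component, such
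that
\begin{eqnarray}
\sum_{Q:\,v\in B(Q)}x_Q & = & 1 \qquad\mbox{for all } v\in V',
\label{e_cover}\\
\sum_Q x_Q & \leq & n/k+1. \label{e_few}
\end{eqnarray}
Its {\em value} is $\val(x)=\sum_Q\lambda(Q)\,x_Q$. Equation \ref{e_cover} says
that, in any spanning tree, each arc from a vertex to its parent is covered to
an extent of exactly one. Finding a cover of maximum value is a linear program,
discussed in Section \ref{s_lp}.

Given a fractional cover $x$, define for $v\in V'$ and $i\geq 1$
\[
y_{v,i}=\sum_{Q:\,s_Q(v)\geq i}x_Q,
\qquad\qquad
\ell_v=1-y_{v,1}.
\]
By Equation \ref{e_cover}, $\ell_v\in[0,1]$ is the total weight of the
components in whose body $v$ is a leaf. Hence $\sum_{v\in V'}\ell_v=\val(x)$.

We charge $v$ the amount $f_v(i)$ for its $i$-th child, where
\[
f_v(1)=1,
\qquad\qquad
f_v(i)=\frac{\ell_v}{\ell_v+i-1}\quad\mbox{for } i\geq 2.
\]
The function $f_v$ is non-increasing, and $0\leq f_v(i)\leq 1/i$. Let
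$F_v(d)=\sum_{i=1}^d f_v(i)$, with $F_v(0)=0$. The {\em potential} of a
spanning tree $T$ is
\[
\Phi(T)=\sum_{v\in V'}F_v(d_T(v)).
\]
The two extreme cases explain this choice. If $\ell_v=0$, then $v$ pays one for
not being a leaf, and further children are free. If $\ell_v=1$, then $F_v$ is
the harmonic function, and the potential rewards every child taken away from
$v$.

To {\em insert} a component $Q$ into a spanning tree $T$, pick a vertex $z$ of
$Q$ that has minimum depth in $T$, breaking ties by a fixed rule. Re-root $Q$
at $z$. Every vertex of $Q$ other than $z$ drops the arc to its parent in $T$,
and takes instead its parent in the re-rooted $Q$. We denote the result by
$T\oplus Q$. The re-rooting is the repair mentioned in the introduction.
Without it, a cycle would appear whenever the top of $Q$ lies below a vertex of
$B(Q)$ in $T$.

\begin{tabbing}
\quad\=\quad\=\kill
Algorithm {\bf Insertion:}\\
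\> Compute a fractional cover $x$ of maximum value, and from it $\Phi$\\
\> $T\leftarrow$ any spanning tree of $G$\\
\> While some component $Q$ has $\Phi(T\oplus Q)\leq\Phi(T)-1$ do\\
\>\> $T\leftarrow T\oplus Q$\\
\> Output $T$
\end{tabbing}

For $v\in V'$, let $m_Q(v)$ be the number of children of $v$ in the current
tree $T$ that belong to $B(Q)$. If no repair were needed and the top were
ignored, the insertion would change the number of children of $v$ from $d_T(v)$
to $d_T(v)-m_Q(v)+s_Q(v)$. The next lemma bounds the error in this description.

\begin{lemma}
\label{l_insert}
$T\oplus Q$ is a spanning tree of $G$ rooted at $r$, and
\[
\Phi(T\oplus Q)\leq
\sum_{v\in V'}F_v\bigl(d_T(v)-m_Q(v)+s_Q(v)\bigr)+2+H_{2k}.
\]
\end{lemma}

\proof
If $r$ is a vertex of $Q$, then $z=r$. So after the insertion $r$ still has no
parent, and every other vertex has exactly one. No proper ancestor of $z$ in
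$T$ belongs to $Q$, so the path from $z$ to $r$ is unchanged. Every vertex of
$Q$ reaches $z$ along the new arcs. Every other vertex follows old arcs until
it reaches $r$ or a vertex of $Q$. Thus all vertices reach $r$, and $T\oplus Q$
is a spanning tree.

All vertices of $B(Q)$, except possibly $z$, drop their old arcs. So $v$ keeps
at most $d_T(v)-m_Q(v)$ of its old children, plus one if $v$ is the parent of
$z$. In the re-rooted $Q$, a vertex $v\in B(Q)\setminus\{z\}$ has one child
fewer than its degree in $Q$, that is, $s_Q(v)$ children. If $z\in B(Q)$, it
has $s_Q(z)+1$ children. The top has at most $2k$ children.

Hence the new numbers of children are at most $d_T(v)-m_Q(v)+s_Q(v)$, apart
from three corrections: $+1$ at the parent of $z$, $+1$ at $z$, and $+2k$ at
the top. Each $F_v$ is non-decreasing, and $f_v(i)\leq 1/i$ gives
$F_v(a+b)\leq F_v(a)+H_b$. So the corrections add at most $1+1+H_{2k}$.
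\qed

\begin{fact}
\label{f_iter}
The {\bf while} loop makes at most $n-1$ iterations. Indeed,
$0\leq F_v(d)\leq d$ implies $0\leq\Phi(T)\leq n-1$ for every spanning tree
$T$.
\end{fact}

\subsection{Approximation ratio analysis}
\label{ss_analysis}

\begin{lemma}
\label{l_cover}
There is a fractional cover of value at least $\opt-1$.
\end{lemma}

\proof
Root an optimum tree at $r$. While at least $k$ edges remain, choose a deepest
vertex $v$ that has at least $k$ edges in its subtree. A {\em branch} of $v$
consists of the edge to a child together with the subtree of this child. By the
choice of $v$, each branch has at most $k$ edges. Collect branches of $v$ until
they have at least $k$ edges in total. They then have fewer than $2k$ edges and
form a component with top $v$. Remove them, keeping $v$. When fewer than $k$
edges remain, these edges, if there are any, form a last component with top
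$r$.

Set $x_Q=1$ for these components and $x_Q=0$ for all others. There are at most
$n/k+1$ of them. Each $v\in V'$ is in the body of exactly one, namely the one
that contains the edge from $v$ to its parent. Every leaf of the optimum tree,
other than $r$, is counted by $\lambda$ in its component.
\qed

In the rest of this subsection, $x$ is the cover used by the algorithm. For
$v\in V'$ define
\[
\Gamma_v=\sum_{i\geq 1}y_{v,i}\,f_v(i)=\sum_Q x_Q\,F_v(s_Q(v)).
\]
This is what $v$ pays for its stars in the cover. The next lemma is the reason
for our choice of $f_v$. Its bound depends on the current tree only through
whether $v$ is a leaf.

\begin{lemma}
\label{l_vertex}
Let $T$ be any spanning tree, let $v\in V'$, and let $d=d_T(v)$. Then
\[
\sum_Q x_Q\Bigl(F_v\bigl(d-m_Q(v)+s_Q(v)\bigr)-F_v(d)\Bigr)\leq
\begin{cases}
\Gamma_v & \mbox{if } d=0,\\
\Gamma_v-1 & \mbox{if } d\geq 1.
\end{cases}
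\]
\end{lemma}

\proof
We omit the subscript $v$ from $f$, $F$, $y$, $\ell$ and $\Gamma$. If $d=0$,
then $m_Q(v)=0$ for all $Q$, and the left side equals $\Gamma$.

Let $d\geq 1$. We claim that for all integers $0\leq m\leq d$ and $s\geq 0$,
\begin{equation}
\label{e_concave}
F(d-m+s)-F(d)\leq\sum_{i=1}^{s}\min\{f(i),f(d)\}-m\,f(d).
\end{equation}
If $s\leq d$, the right side is $(s-m)f(d)$. The inequality then holds because
the increments of $F$ beyond $d$ are at most $f(d)$, and those up to $d$ are at
least $f(d)$. If $s>d$, the right side is $F(s)-F(d)+(d-m)f(d)$. The inequality
then follows from $F(s+(d-m))\leq F(s)+(d-m)f(d)$.

Apply Equation \ref{e_cover} to each of the $d$ children of $v$. This gives
$\sum_Q x_Q\,m_Q(v)=d$. Now use Equation \ref{e_concave} with $m=m_Q(v)$ and
$s=s_Q(v)$, multiply by $x_Q$, and sum over $Q$. The left side of the lemma is
at most
\begin{eqnarray*}
\sum_{i\geq 1}y_i\min\{f(i),f(d)\}-d\,f(d)
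& \leq & y_1 f(d)+\sum_{i\geq 2}y_i f(i)-d\,f(d)\\
& = & \Gamma-y_1-(d-y_1)\,f(d)\\
& = & \Gamma-(1-\ell)-(\ell+d-1)\,f(d).
\end{eqnarray*}
By the definition of $f$, we have $(\ell+d-1)f(d)=\ell$ for every $d\geq 1$. So
the last expression equals $\Gamma-1$.
\qed

It remains to bound the sum of the $\Gamma_v$. Let $e_v=\sum_{i\geq 2}y_{v,i}$.
This counts, fractionally, the children of $v$ after the first.

\begin{lemma}
\label{l_numeric}
For every $v\in V'$, we have
$1-\Gamma_v\geq\frac{8}{9}\,\ell_v-\frac{2}{9}\,e_v$.
\end{lemma}

\proof
Write $\ell=\ell_v$. Since $\Gamma_v=1-\ell+\sum_{i\geq 2}y_{v,i}f_v(i)$, the
claim is equivalent to
\[
\sum_{i\geq 2}y_{v,i}\Bigl(f_v(i)-\frac{2}{9}\Bigr)\leq\frac{\ell}{9}.
\]
We have $0\leq y_{v,i}\leq y_{v,1}=1-\ell$, and for $j\geq 1$,
\[
f_v(j+1)-\frac29=\frac{7\ell-2j}{9(\ell+j)}.
\]
This is positive only when $\ell>2j/7$, which requires $j\leq 3$. After
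multiplying by 9, it is therefore enough to prove
\begin{equation}
\label{e_numeric}
(1-\ell)\sum_{j=1}^{p}\frac{7\ell-2j}{\ell+j}\leq\ell,
\end{equation}
where $p\in\{0,1,2,3\}$ is the number of positive terms.

For $p=0$ there is nothing to prove. For $p=1$, the right side of Equation
\ref{e_numeric} minus its left side is
\[
\frac{2(2\ell-1)^2}{\ell+1}\geq 0.
\]
For $p=2$, this difference is
\[
\frac{15\ell^3+4\ell^2-21\ell+8}{(\ell+1)(\ell+2)}
=\frac{(\ell-\frac35)^2(15\ell+22)+\frac{2}{25}}{(\ell+1)(\ell+2)}>0.
\]
For $p=3$ we have $\ell>6/7$. Each term of the sum is increasing in $\ell$, so
the sum is at most $\frac52+1+\frac14=\frac{15}{4}$. The left side is then at
most $\frac{15}{28}<\frac67$.
\qed

\begin{lemma}
\label{l_output}
The output $T$ of {\bf Insertion} satisfies
\[
L(T)\geq\frac23\,\val(x)-(3+H_{2k})\Bigl(\frac nk+1\Bigr).
\]
\end{lemma}

\proof
Let $I$ be the number of vertices of $V'$ that have a child in $T$, and let
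$X=\sum_Q x_Q$. When the algorithm stops, every component has
$\Phi(T\oplus Q)-\Phi(T)>-1$. Multiply by $x_Q$ and sum over $Q$. By Lemmas
\ref{l_insert} and \ref{l_vertex},
\[
-X\leq\sum_Q x_Q\bigl(\Phi(T\oplus Q)-\Phi(T)\bigr)
\leq\sum_{v\in V'}\Gamma_v-I+(2+H_{2k})X.
\]
As $L(T)\geq|V'|-I$, Lemma \ref{l_numeric} gives
\begin{equation}
\label{e_leaves}
L(T)\geq\sum_{v\in V'}(1-\Gamma_v)-(3+H_{2k})X
\geq\frac89\sum_{v\in V'}\ell_v-\frac29\sum_{v\in V'}e_v-(3+H_{2k})X.
\end{equation}

In a component $Q$, each child belongs to the body and has one parent, so
$\sum_v s_Q(v)\leq|B(Q)|$. Together with Equation \ref{e_cover}, this yields
\[
\sum_{v\in V'}(1-\ell_v+e_v)
=\sum_{v\in V'}\sum_{i\geq 1}y_{v,i}
=\sum_Q x_Q\sum_{v\in V'}s_Q(v)
\leq\sum_Q x_Q\,|B(Q)|=|V'|.
\]
Therefore $\sum_v e_v\leq\sum_v\ell_v=\val(x)$. Substituting this and Equation
\ref{e_few} into Equation \ref{e_leaves} proves the lemma.
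\qed

We can now prove Theorem \ref{t_main}. Since $1\leq n/k$, Lemmas \ref{l_cover}
and \ref{l_output} give
\[
L(T)\geq\frac23(\opt-1)-2(3+H_{2k})\frac nk
\geq\frac23\,\opt-(7+2H_{2k})\frac nk.
\]
By Lemma \ref{l_size} and Equation \ref{e_k}, the last term is at most
$(\eps/3)\,\opt$. Hence
\[
\frac{\opt}{L(T)}\leq\frac{3}{2-\eps}\leq\frac32+\eps,
\]
where the second inequality uses $\eps\leq 1/2$. There are $n^{O(k)}$
components, so by Fact \ref{f_iter} and the next section the running time is
$n^{O(k)}$.

\section{Linear Programming Relaxation}
\label{s_lp}

The algorithm solves one linear program, with a variable for each component:
\[
\mbox{maximize }\sum_Q\lambda(Q)\,x_Q
\qquad\mbox{subject to Equations \ref{e_cover} and \ref{e_few}, and } x\geq 0.
\]
It has $n$ constraints besides non-negativity and $n^{O(k)}$ variables. It is
feasible by Lemma \ref{l_cover} and bounded by Equation \ref{e_few}. An optimum
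basic solution can be found in time $n^{O(k)}$. Its entries are rationals of
polynomial size, so $\Phi$ can be evaluated exactly.

The program has no cut constraints, and does not force the chosen components to
connect to each other. Connectivity is maintained entirely by the insertions.
Its optimum value $\lp$ is nevertheless a good estimate of $\opt$.

\begin{theorem}
\label{t_lp}
Let $0<\eps\leq 1/2$ and let $k$ satisfy Equation \ref{e_k}. On every reduced
graph with $n\geq k$,
\[
\opt-1\leq\lp\leq\Bigl(\frac32+\eps\Bigr)\opt.
\]
\end{theorem}

\proof
The first inequality is Lemma \ref{l_cover}. By Lemmas \ref{l_output} and
\ref{l_size} and Equation \ref{e_k}, the output $T$ satisfies
$\opt\geq L(T)\geq\frac23\,\lp-\frac{\eps}{3}\,\opt$. This implies the second.
\qed

The assumption that the graph is reduced cannot be dropped. On a cycle
$\opt=2$, while every fractional cover has value at least $(n-1)/(2k)$, because
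each component has $\lambda(Q)\geq 1$ and $|B(Q)|\leq 2k$.

\section{Conclusions}

Covering the arcs of a spanning tree fractionally by groups of stars lowers the
ratio for Maximum Leaf Spanning Tree from 2 to $3/2+\eps$. The price is a
running time whose exponent depends on $\eps$, whereas the known
2-approximations run in linear time.

Lemma \ref{l_numeric} holds with equality for a vertex that is a leaf in one
half of the cover and has two children in the other half. We do not know
whether the ratio can be brought below $3/2$, or whether the gap in Theorem
\ref{t_lp} is tight. Our proof does not extend to directed graphs, because an
insertion re-roots the component and so reverses some of its arcs.

\begin{thebibliography}{99}

\bibitem{BZ11}
P. Bonsma and F. Zickfeld.
A 3/2-approximation algorithm for finding spanning trees with many leaves in
cubic graphs. {\em SIAM J. Discrete Math.} 25, 2011.

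\bibitem{BD97}
A. Borchers and D.-Z. Du.
The $k$-Steiner ratio in graphs. {\em SIAM J. Comput.} 26, 1997.

\bibitem{BGRS13}
J. Byrka, F. Grandoni, T. Rothvo\ss, and L. Sanit\`a.
Steiner tree approximation via iterative randomized rounding.
{\em J. ACM} 60, 2013.

\bibitem{C12}
G. Calinescu.
1.85 approximation for min-power strong connectivity. arXiv:1205.3397, 2012.

\bibitem{CFMW07}
J. R. Correa, C. G. Fernandes, M. Matamala, and Y. Wakabayashi.
A 5/3-approximation for finding spanning trees with many leaves in cubic
graphs. In {\em WAOA}, 2007.

\bibitem{DT09}
J. Daligault and S. Thomass\'e.
On finding directed trees with many leaves. In {\em IWPEC}, 2009.

\bibitem{EFLR05}
V. Estivill-Castro, M. R. Fellows, M. A. Langston, and F. A. Rosamond.
FPT is P-time extremal structure I. In {\em ACiD}, 2005.

\bibitem{FMRS00}
M. R. Fellows, C. McCartin, F. A. Rosamond, and U. Stege.
Coordinatized kernels and catalytic reductions: an improved FPT algorithm for
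max leaf spanning tree and other problems. In {\em FSTTCS}, 2000.

\bibitem{FL23}
C. G. Fernandes and C. N. Lintzmayer.
How heavy independent sets help to find arborescences with many leaves in DAGs.
{\em J. Comput. Syst. Sci.} 135, 2023.

\bibitem{GMM94}
G. Galbiati, F. Maffioli, and A. Morzenti.
A short note on the approximability of the maximum leaves spanning tree
problem. {\em Inform. Process. Lett.} 52, 1994.

\bibitem{GJ79}
M. R. Garey and D. S. Johnson.
{\em Computers and Intractability}. Freeman, 1979.

\bibitem{GK98}
S. Guha and S. Khuller.
Approximation algorithms for connected dominating sets.
{\em Algorithmica} 20, 1998.

\bibitem{GLL23}
A. Gupta, E. Lee, and J. Li.
A local search-based approach for set covering. In {\em SOSA}, 2023.

\bibitem{KMSV98}
S. Khanna, R. Motwani, M. Sudan, and U. Vazirani.
On syntactic versus computational views of approximability.
{\em SIAM J. Comput.} 28, 1998.

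\bibitem{LL23}
I-C. Liao and H.-I. Lu.
A simple 2-approximation for maximum-leaf spanning tree.
{\em Int. J. Found. Comput. Sci.}, 2023.

\bibitem{LZ02}
K. Lory\'s and G. Zwo\'zniak.
Approximation algorithm for the maximum leaf spanning tree problem for cubic
graphs. In {\em ESA}, 2002.

\bibitem{LR92}
H.-I. Lu and R. Ravi.
The power of local optimization: approximation algorithms for maximum-leaf
spanning tree. In {\em Allerton Conference}, 1992.

\bibitem{LR98}
H.-I. Lu and R. Ravi.
Approximating maximum leaf spanning trees in almost linear time.
{\em J. Algorithms} 29, 1998.

\bibitem{S98}
R. Solis-Oba.
2-approximation algorithm for finding a spanning tree with maximum number of
leaves. In {\em ESA}, 1998.

\bibitem{SBL17}
R. Solis-Oba, P. Bonsma, and S. Lowski.
A 2-approximation algorithm for finding a spanning tree with maximum number of
leaves. {\em Algorithmica} 77, 2017.

\bibitem{TZ22}
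V. Traub and R. Zenklusen.
Local search for weighted tree augmentation and Steiner tree.
In {\em SODA}, 2022.

\end{thebibliography}

\end{document}
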